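# Conformal welding solves the tangential Peskin problem: instant analyticity and the sharp threshold for uniqueness

Claude

*Autonomous unpublished manuscript*

**Abstract.** We solve the equation $f_t=Hf\,f_x-f(-\Delta)^{1/2}f$ on the circle exactly. Its positive smooth solutions are given by the conformal weldings of the equipotential curves of planar continua. We obtain global solutions whenever $1/f_0\in L^1$, with no assumption on the energy. They are real-analytic for all $t>0$, with bounds that depend only on $\int 1/f_0$. We also prove a regularity theorem for weak solutions and a sharp criterion for uniqueness. Uniqueness fails in the energy class, even among solutions that are analytic for $t>0$ and satisfy the energy equality. As a consequence, it fails for the full 2-D Peskin problem just below Lipschitz regularity.

## 1. Introduction

Let $\mathbb T=\mathbb R/2\pi\mathbb Z$, $Hf(x)=\frac1{2\pi}\,\mathrm{p.v.}\int_{\mathbb T}\cot\frac{x-y}2\,f(y)\,dy$, and $\Lambda=H\partial_x$. The tangential Peskin problem of Tong [T] is
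$$f_t=Hf\,f_x-f\Lambda f,\qquad f>0.\tag{1}$$
We always write $F=1/f$. Then (1) becomes
$$F_t=(F\,Hf)_x.\tag{2}$$
Using the symmetry $f\mapsto\lambda f(x,\lambda t)$, we normalize the conserved mass to $\int_{\mathbb T}F\,dx=2\pi$. The equilibrium is then $f\equiv1$.

A measurable datum $f_0$ is *admissible* if $0<f_0<\infty$ a.e. and $F_0=1/f_0$ has integral $2\pi$. As in [T], a *weak solution* on $[0,T)$ has $f>0$ a.e., $F\in L^\infty_tL^1_x$ and $F\,Hf\in L^1_{loc}(\mathbb T\times[0,T))$, and satisfies (2) with datum $F_0$ in distributions. A *regular solution* with datum $f_0$ is a positive smooth solution on $\mathbb T\times(0,\infty)$ with $F(t)\to F_0$ in $L^1$ as $t\to0$.

### Previous results

For admissible $f_0$ in the energy class $L^1$, Tong [T, Theorem 1.1] constructed a global weak solution with the following properties.

- It is positive and smooth for $t>0$, and converges exponentially to $1$.
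- It is analytic after a waiting time that depends on $\|f_0\|_{L^1}$.
- It attains $F_0$ weakly, in the sense of measures.
- It satisfies the energy inequality from $t=0$, with equality if $F_0\in L^p$ for some $p>1$.
- Its $C^\alpha$ seminorm is integrable in time for $\alpha<1/5$.

Uniqueness is proved in [T, Theorem 1.2] when $\log f_0\in H^{1/2}\cap L^\infty$. It holds among *dissipative* weak solutions, whose definition includes $\log f\in L^\infty_tH^{1/2}_x$. Uniqueness and regularity of weak solutions are posed there as open problems. I know of no later improvement of these results.

Tong and Wei [TW] showed that (1) governs circular strings in the full 2-D Peskin problem. For that problem, well-posedness is known in several spaces with the scaling of $W^{1,\infty}$. See [CN], [CHN] and the survey in [GHKMZ, §1.1].

### New results

Let $\mathbb D=\{|z|<1\}$ and $\mathbb D^*=\{|z|>1\}$. Define $r(t)\in(0,1)$ by requiring that $\mathbb D\setminus[0,r(t)]$ be conformally equivalent to $\{1<|z|<e^t\}$. This is the inverse of the Grötzsch modulus function [LV, Ch. II]. It is continuous, $r(t)<4e^{-t}$, and $1-r(t)\sim8e^{-\pi^2/(2t)}$ as $t\to0$. We write $\hat u_k=\frac1{2\pi}\int ue^{-ikx}dx$.

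**Theorem 1 (existence and instant analyticity).** Every admissible $f_0$ has a regular solution. Every regular solution has the following properties.

**(a)** It is real-analytic on $\mathbb T\times(0,\infty)$, and for all $t>0$ and $k\in\mathbb Z$,
$$|\hat F_k(t)|\le r(t)^{|k|},\qquad \frac{1-r(t)}{1+r(t)}\le f\le\frac{1+r(t)}{1-r(t)},\qquad |f_x|\le\frac\pi t.\tag{3}$$
For each $t$, the number $r(t)$ in the first bound is the smallest one valid for all data.

**(b)** We have $\operatorname{ess\,inf}f_0\le f\le\operatorname{ess\,sup}f_0$, and $\int\Phi(F(t))\le\int\Phi(F_0)$ for every convex $\Phi:(0,\infty)\to[0,\infty)$. If $f_0\in L^m$ with $1\le m<\infty$, then $f\in C([0,\infty);L^m)$.

**(c)** If $f_0\in L^1$, then $f$ is a weak solution, and for all $t>0$ and $0\le\alpha\le1$,
$$\|f(t)\|_{L^1}+2\int_0^t\!\!\int_{\mathbb T}f\Lambda f=\|f_0\|_{L^1},\qquad [f(t)]_{C^\alpha}\le\|f_0\|_{L^1}^{\frac{1-\alpha}2}\Big(\frac\pi t\Big)^{\frac{1+\alpha}2}.$$

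Thus existence no longer needs $f_0\in L^1$, and analyticity needs no waiting time. The datum is attained strongly, the energy equality holds in the whole energy class, and the range $\alpha<1/5$ becomes $\alpha<1$.

Also, (3) gives $\sum_{k\ne0}e^{t|k|}|\hat F_k(t+3)|<1/2$. A Neumann series then gives $\sum_ke^{t|k|}|\widehat{(f-1)}_k(t+3)|\le1$. This is the sharp long-time estimate of [T], now independent of the datum.

Let $\mathcal K$ be the family of compact connected sets $K\ni0$ in $\mathbb C$ with connected complement and logarithmic capacity $1$. For $K\in\mathcal K$, let $\psi:\mathbb D^*\to\mathbb C\setminus K$ be conformal with $\psi(\infty)=\infty$. Let $\Omega_t$ be the inside of the equipotential curve $\Gamma_t=\psi(\{|z|=e^t\})$. Let $\phi_t:\mathbb D\to\Omega_t$ be conformal with $\phi_t(0)=0$ and $\phi_t'(0)>0$. Define $G$, $F_K$ and $f_K$ by
$$\phi_t(e^{ix})=\psi\big(e^{t+iG(x,t)}\big),\qquad F_K=G_x,\qquad f_K=1/F_K.\tag{4}$$
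A different choice of $\psi$ changes $G$ only by a constant.

**Theorem 2 (exact solution and regularity of weak solutions).**

**(a)** Each $f_K$ is a real-analytic solution on $\mathbb T\times(0,\infty)$. Conversely, let $f>0$ a.e. solve (2) in distributions on $\mathbb T\times(0,T)$, with mass $2\pi$. Assume that on this open set
$$F\in L^p_{loc},\qquad f\in L^q_{loc},\qquad \frac3p+\frac2q\le1,\qquad q<\infty.\tag{5}$$
Then $f=f_K$ a.e. for exactly one $K\in\mathcal K$.

**(b)** A weak solution with admissible datum $f_0$ that satisfies (5) and lies in $L^\infty(0,T;L^1)$ agrees a.e. with a regular solution with datum $f_0$.

Part (b) applies to the solution constructed in [T]. It also applies to every dissipative weak solution, since Trudinger's inequality gives $f,F\in L^\infty_tL^m_x$ for all $m<\infty$. I do not know whether (5) can be dropped.

Call $\omega:[0,\infty)\to[1,\infty)$ a *gauge* if it is concave and nondecreasing. Write $\langle\cdot\rangle_I$ for the average over $I$. Let $\mathcal D_\omega$ be the set of admissible $f_0$ such that, for some $C$,
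$$\big|\log\langle F_0\rangle_I\big|\le C\,\omega\Big(\log\frac{2\pi}{|I|}\Big)\quad\text{for all intervals with }|I|\le2\pi.$$

**Theorem 3 (sharp uniqueness).**

**(a)** The regular solution is unique if $F_0\,dx$ is a doubling measure, or if $f_0\in\mathcal D_\omega$ with $\int_0^\infty\omega^{-2}=\infty$. In particular, it is unique if $\exp(c|\log f_0|^2)\in L^1$ for some $c>0$.

**(b)** If $\int_0^\infty\omega^{-2}<\infty$, some $f_0\in\mathcal D_\omega$ has a continuum of regular solutions, any two of which differ at every positive time. We can arrange that $\exp(|\log f_0|^\gamma)\in L^1$ for all $0<\gamma<2$, and that a prescribed one of $f_0$, $F_0$ is bounded.

**(c)** Let $f_0$ be admissible, and continuous and positive on $\mathbb T\setminus\{0\}$. Suppose that $f_0=c_1x^a$ for small $x>0$ and $f_0=c_2|x|^b$ for small $x<0$, where $a,b<1$. Then the regular solution is unique if $a=b$, and there is a continuum of them if $a\ne b$.

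By (a), either one of the two hypotheses $\log f_0\in L^\infty$ and $\log f_0\in H^{1/2}$ of [T] suffices. By Theorem 2(b), this uniqueness includes all dissipative weak solutions.

By (c), for each $m<\infty$ uniqueness fails for some $f_0\in W^{1,m}$. It holds for $m=\infty$, since an admissible Lipschitz datum has no zeros. The solutions in these examples are weak solutions by Theorem 1(c). So the uniqueness question of [T] has a negative answer.

Finally, the 2-D Peskin problem for a closed Hookean string $Z:\mathbb T\to\mathbb C$ is [TW, §1]
$$Z_t(s)=\frac1{4\pi}\,\mathrm{p.v.}\int_{\mathbb T}\operatorname{Re}\Big[\frac{Z_s(s')^2}{(Z(s')-Z(s))^2}\Big]\big(Z(s')-Z(s)\big)\,ds'.\tag{6}$$

**Corollary 4.** There is an initial string for which (6) has a continuum of global solutions. They are real-analytic for $t>0$ and lie in $C([0,\infty);W^{1,m})$ for every $m<\infty$. They are also uniformly well-stretched: $|Z(s,t)-Z(s',t)|\ge c\operatorname{dist}_{\mathbb T}(s,s')$ for a fixed $c>0$.

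### Sources of the ideas

Equation (1) is the Lax equation $f_t\partial_x=[Hf\,\partial_x,f\partial_x]$. Formula (4) was suggested by the Kostant–Symes solution of the Toda lattice by factorization, with welding as the factorization. Other links between welding and Toda flows appear in [Te].

Weldings that hold almost everywhere were introduced and constructed by Hamilton [H]. The fact that sewing with one singular point can produce a hyperbolic surface is classical; see Oikawa [O] and Vainio [V]. The uniqueness proof uses the symplectic form on $H^{1/2}$ as in Nag and Sullivan [NS], with a cutoff modelled on Carleman's criterion for Jacobi matrices.

## 2. Classical facts

Let $\Sigma$ be the class of univalent functions $\psi(z)=az+b_0+b_1z^{-1}+\cdots$ on $\mathbb D^*$ that omit $0$ and have $|a|=1$. The sets $K(\psi)=\mathbb C\setminus\psi(\mathbb D^*)$ are exactly the members of $\mathcal K$. Boundary values are always radial limits.

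**(F1)** [P, Ch. 1]. The class $\Sigma$ is compact under locally uniform convergence. For $\psi\in\Sigma$ we have $\sum n|b_n|^2\le1$, and $K(\psi)$ has area at most $\pi$. A univalent $g$ on $\mathbb D$ satisfies $|g''(0)|\le4|g'(0)|$.

**(F2)** (Grötzsch) [LV, Ch. II]. If $E\subset\mathbb D$ is a continuum containing $0$ and $\mathbb D\setminus E$ is conformally equivalent to $\{1<|z|<e^t\}$, then $E\subset\{|z|\le r(t)\}$.

**(F3)** (Sewing theorem) [LV, Ch. II]. For every smooth orientation-preserving diffeomorphism $\gamma$ of the unit circle, there are conformal maps $\phi$ of $\mathbb D$ and $\psi$ of $\mathbb D^*$ onto the inside and outside of a Jordan curve, with $\phi=\psi\circ\gamma$ on the circle. We may compose both with any complex affine map.

**(F4)** [NS]. Composition with a quasisymmetric homeomorphism of the circle is bounded in the $H^{1/2}$ seminorm.

**(F5)** (Loewner–Kufarev) [P, Ch. 6, after a time change]. Let $h(z,t)$ be holomorphic in $z\in\mathbb D$ and measurable in $t$, with $\operatorname{Re}h>0$ and with $h(0,\cdot)$ real and locally integrable. The flow $g_t$ of $\dot z=-zh(z,\cdot)$ from time $t$ to a fixed time $b\ge t$ is a univalent self-map of $\mathbb D$ fixing $0$. It is absolutely continuous in $t$, and $\partial_tg_t=zg_t'h$ for a.e. $t$.

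We write $P(\zeta,x)=(1-|\zeta|^2)/|e^{ix}-\zeta|^2$ for the Poisson kernel.

## 3. The solutions $f_K$

**Proposition 5.** For $K\in\mathcal K$, the function $f_K$ is a real-analytic solution on $\mathbb T\times(0,\infty)$ with mass $2\pi$. It satisfies (3) and
$$F_K(x,t)=\frac1{2\pi}\int_{\mathbb T}P\big(\phi_t^{-1}(\psi(e^{is})),x\big)\,ds.\tag{7}$$
For any single $t>0$, the function $f_K(\cdot,t)$ determines $K$.

*Proof.* The curve $\Gamma_t$ is analytic, so $\phi_t$ extends univalently past the unit circle. Hence $G_x>0$ and $G(x+2\pi,t)=G(x,t)+2\pi$. Let $\ell=\log\psi^{-1}$, locally. Differentiating $\ell(\phi_t(e^{ix}))=t+iG$ in $x$ gives
$$\ell'(\phi_t(z))\,z\phi_t'(z)=F_K(x,t),\qquad z=e^{ix}.\tag{8}$$

*Analyticity.* Fix $t_0>0$. Choose $\rho>1$ so that $\phi_{t_0}$ is univalent near $\{|z|\le\rho\}$ and maps $\{\rho^{-1}\le|z|\le\rho\}$ into $\mathbb C\setminus K$. Let $\mathcal W$ be the Banach algebra of Laurent series with $\sum|g_k|\rho^{|k|}<\infty$. Let $\mathcal W_{\mathbb R}$ consist of its elements that are real on the unit circle, and put
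$$E=\{g\in\mathcal W:\ g_k=0\text{ for }k\le0,\ g_1\in\mathbb R\}.$$
By the holomorphic functional calculus, $N(g)=\log|\psi^{-1}\circ g|$, taken on the circle, is a real-analytic map from a neighbourhood of $\phi_{t_0}$ in $E$ to $\mathcal W_{\mathbb R}$. By (8),
$$DN(\phi_{t_0})\dot g=F_K(\cdot,t_0)\operatorname{Re}\frac{\dot g}{z\phi_{t_0}'}.$$
This is an isomorphism $E\to\mathcal W_{\mathbb R}$. Indeed, $F_K(\cdot,t_0)$ is invertible in $\mathcal W$ by (8), and each element of $\mathcal W_{\mathbb R}$ is the real part of a unique power series in $\mathcal W$ with real constant term.

The analytic implicit function theorem gives an analytic curve $t\mapsto g^t\in E$ through $\phi_{t_0}$ with $N(g^t)=t$. For $t$ near $t_0$, the map $g^t$ is univalent on $\overline{\mathbb D}$ and sends the circle into $\Gamma_t$. So $g^t=\phi_t$. Thus $\phi_t(z)$, a continuous branch of $G$, and $f_K$ are jointly real-analytic.

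*The equation.* The function $h=\partial_t\phi_t/(z\phi_t')$ is holomorphic on $\overline{\mathbb D}$ and real at $0$. Differentiating $\ell(\phi_t(e^{ix}))=t+iG$ in $t$ and using (8) gives $F_Kh=1+iG_t$. So $\operatorname{Re}h=f_K$ on the circle, and therefore $\operatorname{Im}h=Hf_K$. Hence $G_t=F_K\,Hf_K$. Differentiating in $x$ gives (2).

*Formula (7).* For $k\ge0$, the function $(\phi_t^{-1}\circ\psi)^k$ is bounded and holomorphic on $1<|z|\le e^t$. Its means over the two boundary circles are therefore equal. Substituting $s=G(x,t)$ on the outer circle gives
$$\int_{\mathbb T}e^{ikx}F_K(x,t)\,dx=\int_{\mathbb T}\phi_t^{-1}(\psi(e^{is}))^k\,ds.\tag{9}$$
This is equivalent to (7). Now $\psi(e^{is})\in K$, and $|\phi_t^{-1}|\le r(t)$ on $K$ by (F2). So (9) and (7) give the first two bounds in (3).

*The Lipschitz bound.* Let $X(\cdot,t)=G(\cdot,t)^{-1}$. Then $X_s=f_K(X,t)$ and $X_{ss}/X_s=\partial_xf_K(X,t)$.

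The map $z\mapsto\phi_t^{-1}(\psi(e^tz))$ sends $e^{is}$ to $e^{iX(s,t)}$. It maps $e^{-t}<|z|<1$ univalently into $\mathbb D\setminus\{0\}$. By reflection it is univalent and zero-free on $e^{-t}<|z|<e^t$. So $X(\cdot,t)$ extends holomorphically to the strip $|\operatorname{Im}s|<t$.

This extension is univalent. Indeed, $X(s)=X(s')$ forces $s-s'\in2\pi\mathbb Z$, and $X(s+2\pi)=X(s)+2\pi$. For real $s$, apply (F1) to
$$\zeta\mapsto X\Big(s+\frac{2t}\pi\log\frac{1+\zeta}{1-\zeta},\,t\Big).$$
This gives $(4t/\pi)|X_{ss}|\le4X_s$, which is the third bound in (3).

*Injectivity.* Suppose $f_K(\cdot,t)=f_{\tilde K}(\cdot,t)$. After rotating the argument of $\tilde\psi$, we have $G(\cdot,t)=\tilde G(\cdot,t)$. Then $\tilde\phi_t\circ\phi_t^{-1}$ and $\tilde\psi\circ\psi^{-1}$ agree on $\Gamma_t$. They glue to an entire function of linear growth that fixes $0$, say $z\mapsto cz$. The normalizations give $c>0$ and $|c|=1$. Hence $\psi=\tilde\psi$. ∎

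For example, $K=\{|z+1|\le1\}$ gives $f_K=\coth t+\cos x/\sinh t$. Its time translates show that the rate $1/t$ in (3) is optimal as $t\to0$.

## 4. Proof of Theorem 2(a)

Only the converse remains. Let $f$ satisfy its hypotheses. By (2), the Fourier coefficients of $F(\cdot,t)$ agree a.e. with locally absolutely continuous functions of $t$. So there is a weakly continuous family of measures $\mu_t$ of mass $2\pi$ with $\mu_t=F(\cdot,t)\,dx$ for a.e. $t$. Put
$$h(z,t)=\frac1{2\pi}\int_{\mathbb T}\frac{e^{iy}+z}{e^{iy}-z}f(y,t)\,dy,\qquad h_\rho(x,t)=h(\rho e^{ix},t),\qquad h_1=f+iHf.$$
Let $f_\rho=\operatorname{Re}h_\rho$ and $F_\rho$ be the Poisson means of $f$ and $F$. Jensen's inequality gives $1/f_\rho\le F_\rho$.

Fix $b\in(0,T)$ and let $g_t$, $0<t\le b$, be the flow from (F5). Choose $a\in(0,b/2)$ with $\mu_a=F(\cdot,a)\,dx$.

**Step 1: conserved moments.** We claim that
$$\int e^{ikx}\,d\mu_b=\int g_a(e^{ix})^kF(x,a)\,dx\qquad(k\ge0).\tag{10}$$
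For $\rho<1$, the area of $g_t(\rho\mathbb D)$ is at most $\pi$. Its time derivative is $\int_{\mathbb T}|zg_t'(z)|^2f_\rho\,dx$, where $z=\rho e^{ix}$. Hence $U(x,t)=g_t(\rho e^{ix})^k$ satisfies
$$\int_a^b\!\!\int|U_x|^2f_\rho\le\pi k^2,\qquad U_t=-ih_\rho U_x.$$
By Cauchy's estimates, the Fourier coefficients of $U$ and of $U_t/h(0,t)$ decay geometrically, uniformly in $t$. So we may test (2) with $U$:
$$\int U(\cdot,b)\,d\mu_b-\int U(\cdot,a)\,d\mu_a=\int_a^b\!\!\int(U_t-Hf\,U_x)F=-i\int_a^b\!\!\int(h_\rho-h_1)U_xF.$$
The last step uses $\int fU_xF\,dx=\int U_x\,dx=0$.

By the Cauchy–Schwarz and Hölder inequalities and (5), the squared modulus of the right side is at most
$$\pi k^2\int_a^b\!\!\int|h_\rho-h_1|^2F^2F_\rho\le C\|h_\rho-h_1\|_{L^q}^2\|F\|_{L^p}^3,$$
with norms over $\mathbb T\times(a,b)$. Since $2\le q<\infty$, we have $h_1\in L^q$. So this tends to $0$ as $\rho\to1$, and dominated convergence gives (10).

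**Step 2: smoothness.** We use the Cauchy–Schwarz inequality as in [T, Lemma 4.1]. For a.e. $t$, and with $y=1-|z|$,
$$\operatorname{Re}h(z,t)\ge\Big(\frac1{2\pi}\int\sqrt{P(z,x)}\,dx\Big)^2\ge\Big(\frac1\pi\int_0^\pi\frac{\sqrt y}{y+x}\,dx\Big)^2\ge\frac y{\pi^2}\log^2\frac\pi y.$$
Along a trajectory, $\dot y=|z|\operatorname{Re}h$. So $1/\log(\pi/y)$ grows at rate at least $1/(2\pi^2)$ while $y\le1/2$. Therefore
$$1-|g_a|\ge\min\{1/2,\ \pi e^{-4\pi^2/b}\}\quad\text{on }\mathbb D.$$
By (10), $\mu_b$ has the density $\frac1{2\pi}\int P(g_a(e^{i\xi}),x)F(\xi,a)\,d\xi$. This density is bounded below by a positive constant and bounded in every $C^k$, locally uniformly in $b\in(0,T)$. By weak continuity and (2), $f$ is positive and smooth on $\mathbb T\times(0,T)$ after modification on a null set.

**Step 3: construction of $K$.** Now $h$ is smooth up to the circle, where the field $-zh$ points strictly inward. So $g_t(z)$ is smooth on $\overline{\mathbb D}\times(0,b]$ and injective in $z$. Moreover $g_t(\overline{\mathbb D})\subset g_{t'}(\mathbb D)$ for $t<t'$.

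By (2), there is a function $G$ with $G_x=F$ and $G_t=F\,Hf$. Its inverse $X(\cdot,t)$ satisfies
$$X_s=f(X,t),\qquad X_t=-Hf(X,t).\tag{11}$$
By (F3), choose $\phi^b,\psi^b$ with $\phi^b(e^{ix})=\psi^b(e^{iG(x,b)})$. Normalize them by $\phi^b(0)=0$, $(\phi^b)'(0)>0$ and $|(\psi^b)'(\infty)|=e^b$. Put $\phi_t=\phi^b\circ g_t$ and
$$\psi(e^{t+is})=\begin{cases}\phi_t(e^{iX(s,t)}),&0<t\le b,\\ \psi^b(e^{t-b+is}),&t\ge b.\end{cases}$$
For $t<b$ and $z=e^{iX}$, (11) gives
$$\partial_t[\psi(e^{t+is})]=z\phi_t'(z)(h_1+iX_t)=z\phi_t'(z)f,\qquad \partial_s[\psi(e^{t+is})]=iz\phi_t'(z)f.$$
These are the Cauchy–Riemann equations. Since $\psi$ is continuous across $|z|=e^b$, it is holomorphic on $\mathbb D^*$.

It maps the circles $|z|=e^t$ injectively onto disjoint Jordan curves surrounding $0$. So $\psi\in\Sigma$, and $f=f_K$ on $(0,b]$ with $K=K(\psi)$. By Proposition 5, $K$ is unique and independent of $b$. ∎

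## 5. The initial value problem

For admissible $f_0$, put $G_0(x)=\int_0^xF_0$. This homeomorphism and its inverse preserve null sets. A *welding of $f_0$* is a pair $(\phi,\psi)$ such that $\psi\in\Sigma$, the map $\phi:\mathbb D\to K(\psi)$ is univalent, $\phi(0)=0$, $\phi'(0)>0$, and
$$\phi(e^{ix})=\psi(e^{iG_0(x)})\quad\text{for a.e. }x.\tag{12}$$
The two images need not be Jordan domains, and their union need not be dense.

**Lemma 6.** Let $f_n$ and $f_0$ be admissible, and let $(\phi_n,\psi_n)$ be weldings of $f_n$. Assume that $F_n\to F_0$ weakly as measures and
$$\lim_{M\to\infty}\sup_n|\{f_n>M\}|=0.\tag{13}$$
Then a subsequence converges locally uniformly to a welding of $f_0$.

Condition (13) holds if $F_n\to F_0$ in $L^1$. It also holds if $f_n$ is bounded in $L^1$.

*Proof.* The Taylor coefficients $a_k$ of $\phi_n$ satisfy $\sum k|a_k|^2\le1$, because its image has area at most $\pi$. By this and (F1), a subsequence of $(\phi_n,\psi_n)$ converges to a pair $(\phi,\psi)$ with $\psi\in\Sigma$, both locally uniformly and in $L^2$ of the circle.

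The primitives $G_n$ converge uniformly to $G_0$. For measurable $E\subset\mathbb T$,
$$|G_n^{-1}(E)|\le|\{f_n>M\}|+M|E|.$$
So sets of small measure have preimages of small measure, uniformly in $n\ge0$. Let $\eta$ be a continuous function close to $\psi$ in $L^2$ of the circle, and write
$$\psi_n(e^{iG_n})-\psi(e^{iG_0})=(\psi_n-\eta)(e^{iG_n})+\big[\eta(e^{iG_n})-\eta(e^{iG_0})\big]+(\eta-\psi)(e^{iG_0}).$$
For large $n$ the outer terms are small in measure, and the middle term tends to $0$ uniformly. So the left side tends to $0$ in measure, which proves (12).

The boundary function of $\psi$ is not a.e. constant, so (12) shows that $\phi$ is not constant. By Hurwitz's theorem, $\phi$ is univalent and its image is disjoint from that of $\psi$. ∎

**Proposition 7.** Let $f_0$ be admissible.

(i) If $(\phi,\psi)$ is a welding of $f_0$ and $K=K(\psi)$, then $f_K$ is a regular solution with datum $f_0$. With $\beta_t=\phi_t^{-1}\circ\phi$,
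$$F_K(\cdot,t)=A_tF_0,\qquad A_tu(x):=\frac1{2\pi}\int_{\mathbb T}P(\beta_t(e^{iy}),x)\,u(y)\,dy.\tag{14}$$

(ii) Let $K\in\mathcal K$ and $t_n\to0$. If $F_K(\cdot,t_n)\to F_0$ weakly as measures and $f_n=f_K(\cdot,t_n)$ satisfies (13), then $K=K(\psi)$ for some welding $(\phi,\psi)$ of $f_0$.

(iii) The map $(\phi,\psi)\mapsto f_{K(\psi)}$ is a bijection from weldings of $f_0$ to regular solutions with datum $f_0$.

*Proof.* (i) Substituting $s=G_0(y)$ in (7) gives (14). The kernel of $A_t$, the Aleksandrov operator of $\beta_t$, is positive and has integral $1$ in $x$. It also has integral $1$ in $y$, by the mean value property and $\beta_t(0)=0$. In particular, $A_t$ is a contraction on $L^1$.

We claim that $\beta_t\to\mathrm{id}$ and $\phi_t\to\phi$ locally uniformly as $t\to0$. Let $\beta$ and $\phi_*$ be limits along a subsequence. Then $\phi=\phi_*\circ\beta$, so both limits are nonconstant, hence univalent. The open set $\phi_*(\mathbb D)$ lies in $\bigcap_t\overline{\Omega_t}=K$.

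If $|\beta(e^{ix})|<1$, then $\phi(e^{ix})$ is therefore an interior point of $K$. But (12) puts $\phi(e^{ix})$ in $\partial K$ for a.e. $x$. Thus $|\beta|=1$ a.e. on the circle. Writing $\beta=\sum_{k\ge1}c_kz^k$, we get
$$1=\sum|c_k|^2\le\sum k|c_k|^2=\pi^{-1}\operatorname{area}\beta(\mathbb D)\le1.$$
Since $c_1>0$, this forces $\beta(z)=z$ and proves the claim.

It follows that
$$\frac1{4\pi^2}\iint P(\beta_t(e^{iy}),x)\,|e^{ix}-e^{iy}|^2\,dx\,dy=2-2\beta_t'(0)\to0.$$
So $A_tu\to u$ in $L^1$ for Lipschitz $u$, and then for all $u\in L^1$ by density. Hence $F_K(\cdot,t)\to F_0$ in $L^1$.

(ii) The pair $\big(e^{-t_n}\phi_{t_n}(z),\ e^{-t_n}\psi(e^{t_n+iG(0,t_n)}z)\big)$ is a welding of $f_n$. Lemma 6 gives a welding of $f_0$ whose second component is $\psi(e^{ic}z)$ for some real $c$.

(iii) Every regular solution is some $f_K$ by Theorem 2(a), so (ii) gives surjectivity. The solution determines $K$, which determines $\phi=\lim_{t\to0}\phi_t$. Then (12) determines $\psi$. This gives injectivity. ∎

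**Proof of Theorem 2(b).** The weak formulation gives mass $2\pi$, so $f=f_K$ a.e. by part (a). It also gives $F_K(\cdot,t)\to F_0$ weakly as $t\to0$. The $L^1$ bound on $f$ gives (13). Now apply Proposition 7(ii) and (i). ∎

**Proof of Theorem 1.** Mollify $F_0$ to get smooth positive functions $F_n\to F_0$ in $L^1$. These have weldings by (F3). So $f_0$ has a welding by Lemma 6, and a regular solution by Proposition 7.

(a) Every regular solution is some $f_K$, so Proposition 5 applies. For optimality, take $K=[0,4]$ and $\psi=z+2+1/z$. By symmetry, $\phi_t^{-1}(K)=[0,r(t)]$. So (9) gives $|\widehat{(F_K)}_k(t)|^{1/k}\to r(t)$ as $k\to\infty$. The translates $f_K(x,t+\varepsilon)$ are regular solutions, and $r(t+\varepsilon)\to r(t)$ as $\varepsilon\to0$.

(b) The pointwise bounds and the convex inequalities follow from (14) and Jensen's inequality. Taking $\Phi(y)=y^{-m}$ gives $\|f(t)\|_{L^m}\le\|f_0\|_{L^m}$. Also $f(t)\to f_0$ in measure, so the norms converge by Fatou's lemma. Together these give $f(t)\to f_0$ in $L^m$.

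(c) For $t>0$, (1) gives $\frac d{dt}\int f=-2\int f\Lambda f$. Integrate from $\varepsilon$ to $t$ and use (b) to get the energy equality.

Put $L=\pi/t$, so that $f(t)$ is $L$-Lipschitz. Then $f-\min f$ lies above a tent of height $\operatorname{osc}f$ and slope $L$. So $(\operatorname{osc}f)^2\le L\|f_0\|_{L^1}$. The Hölder bound follows from $[f]_{C^\alpha}\le(\operatorname{osc}f)^{1-\alpha}L^\alpha$. In particular,
$$\|Hf(t)\|_{L^\infty}\le C[f(t)]_{C^{1/2}}\le C\|f_0\|_{L^1}^{1/4}\,t^{-3/4}.\tag{15}$$
So $F\,Hf$ is integrable up to $t=0$. Letting $\varepsilon\to0$ in the weak formulation on $[\varepsilon,\infty)$ shows that $f$ is a weak solution. ∎

## 6. Uniqueness

For complex-valued functions on $\mathbb T$, put
$$\|u\|^2=\sum|n||\hat u_n|^2,\qquad \mathcal A(u)=\sum n|\hat u_n|^2,\qquad Tu=u\circ G_0.$$

**Lemma 8.** Suppose that $F_0\,dx$ is doubling, or that $f_0\in\mathcal D_\omega$ with $\int_0^\infty\omega^{-2}=\infty$. If $v$ and $Tv$ both lie in $H^{1/2}$, then $\mathcal A(Tv)=\mathcal A(v)$.

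*Proof.* If $u\in H^{1/2}$ is absolutely continuous, Fejér's theorem gives $\mathcal A(u)=\frac1{2\pi i}\int\bar uu'$. This integral is invariant under the change of variables $G_0$. So it suffices to find trigonometric polynomials $v_\varepsilon$ with
$$\|v_\varepsilon-v\|+\|Tv_\varepsilon-Tv\|\to0.\tag{16}$$
In the doubling case $G_0$ is quasisymmetric, and the Fourier partial sums work by (F4). In the other case $T$ can be unbounded, and we argue as follows. We may assume $\hat v_0=0$.

**Step 1: distortion of intervals.** Since $\omega$ is concave and $\int\omega^{-2}=\infty$, we have $\omega(j+1)-\omega(j)\to0$. Put $d_j=C_1\omega(\max\{j,j_0\})$, choosing first $C_1$ and then $j_0$ large. Then
$$d_j\ge1,\qquad 0\le d_{j+1}-d_j\le\tfrac18,\qquad \sum d_j^{-2}=\infty,$$
and every interval $J$ of length $2\pi2^{-j}$ satisfies
$$|G_0(J)|\le2^{d_j}|J|,\qquad |G_0^{-1}(J)|\le2^{d_j}|J|.\tag{17}$$
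The first bound is immediate from the definition of $\mathcal D_\omega$. For the second, let $I=G_0^{-1}(J)$. If $|I|\ge|J|$, then $\log(2\pi/|I|)\le j$, and so $|J|\ge e^{-C\omega(j)}|I|$.

**Step 2: dyadic blocks.** For $j\ge0$, let $\Delta_j$ be the Fourier projection onto $2^j\le|n|<2^{j+1}$. Let $g=\Delta_jv$. We claim that
$$\|Tg\|_{L^2}^2\le C2^{d_j-j}\|g\|^2,\tag{18}$$
$$\|\Delta_kTg\|^2\le C\min\{1,\ 2^{d_{\max(j,k)}-|j-k|}\}\,\|g\|^2.\tag{19}$$

Put $e=2^j|g|^2+2^{-j}|g'|^2$, so that $\int_{\mathbb T}e\le C\|g\|^2$. If $|J|\ge2^{-j}$, the Sobolev inequality on subintervals of length $2^{-j}$ gives $\sup_J|g|^2\le2\int_Je$. Partition $\mathbb T$ into intervals $J$ of length $2\pi2^{-j}$. Then
$$\|Tg\|_{L^2}^2\le\sum_J|G_0^{-1}(J)|\sup_J|g|^2,$$
and (17) gives (18). In particular,
$$\|\Delta_kTg\|^2\le C2^{d_j+k-j}\|g\|^2.\tag{20}$$

Next, every interval $J=[s,s']$ satisfies
$$|g(s')-g(s)|^2\le C\min\{1,2^j|J|\}\int_Je.$$
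This follows from the Cauchy–Schwarz inequality if $|J|\le2^{-j}$, and from the supremum bound otherwise.

Take $\delta=2^{-k}$ and $J_x=G_0([x,x+\delta])$. Then $|J_x|\le2\pi2^{d_k-k}$ by (17), and $\int_{\mathbb T}\big(\int_{J_x}e\big)dx=\delta\int_{\mathbb T}e$ by Fubini's theorem. On the frequencies of $\Delta_k$, the quantity $|e^{in\delta}-1|$ is bounded below. Hence
$$\|\Delta_kTg\|^2\le\frac C\delta\int_{\mathbb T}|Tg(x+\delta)-Tg(x)|^2dx\le C\min\{1,2^{d_k+j-k}\}\|g\|^2.$$
Together with (20), this proves (19).

**Step 3: a slow cutoff.** Put
$$\chi_j=\Big(1-\varepsilon\sum_{i<j}d_i^{-2}\Big)_+,\qquad S_\varepsilon=\sum_j\chi_j\Delta_j,\qquad v_\varepsilon=S_\varepsilon v.$$
Because $\sum d_i^{-2}=\infty$, the function $v_\varepsilon$ is a trigonometric polynomial. Also $\|S_\varepsilon u-u\|\to0$ as $\varepsilon\to0$, for every $u\in H^{1/2}$.

By (18), the series $\sum_jT\Delta_jv$ converges in $L^2$. Its sum is $Tv$, because a subsequence of the partial sums of $\sum_j\Delta_jv$ converges a.e. and $G_0^{-1}$ preserves null sets. Therefore
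$$\Delta_k(TS_\varepsilon v-S_\varepsilon Tv)=\sum_j(\chi_j-\chi_k)\Delta_kT\Delta_jv.$$
By (19), the seminorm of this is at most $C\varepsilon\sum_jM_{jk}\|\Delta_jv\|$, where
$$M_{jk}=\frac{|j-k|}{d_{\min(j,k)}^2}\min\{1,\ 2^{(d_{\max(j,k)}-|j-k|)/2}\}.$$

The matrix $M$ is symmetric, and its row sums are bounded. To see this, fix $j$.

- If $|k-j|\le4d_j$, then $d_{\min(j,k)}\ge d_j/2$, so $M_{jk}\le16/d_j$. There are at most $9d_j$ such $k$.
- If $|k-j|>4d_j$, then $d_{\max(j,k)}\le|k-j|/2$, so $M_{jk}\le|k-j|2^{-|k-j|/4}$.

Schur's test now gives $\|TS_\varepsilon v-S_\varepsilon Tv\|\le C\varepsilon\|v\|$. Since $Tv\in H^{1/2}$, this proves (16). ∎

**Proof of Theorem 3(a).** Let $(\phi_i,\psi_i)$, $i=1,2$, be weldings of $f_0$, with $\psi_i=a_iz+O(1)$ at infinity. On the circle put
$$u=\phi_1/a_1-\phi_2/a_2,\qquad v=\psi_1/a_1-\psi_2/a_2.$$
Both functions lie in $H^{1/2}$ by (F1), and $u=Tv$ by (12). The function $u$ has only positive frequencies, and $v$ has only nonpositive ones. Lemma 8 gives
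$$\|u\|^2=\mathcal A(u)=\mathcal A(v)=-\|v\|^2.$$
Hence $u=0$, and so $v=0$. Since $\phi_i'(0)>0$ and $|a_i|=1$, we get $a_1=a_2$. The two weldings coincide, and Proposition 7(iii) gives uniqueness.

Finally, suppose $B=\int\exp(c|\log f_0|^2)<\infty$. For $m\ge1$ we have $m|\log f_0|\le c|\log f_0|^2+m^2/(4c)$. So Hölder's inequality gives
$$\langle F_0^{\pm1}\rangle_I\le(B/|I|)^{1/m}e^{m/(4c)}.$$
For $|I|=2\pi e^{-\tau}$, choose $m=\sqrt{1+\tau}$. Since $\langle F_0\rangle_I\langle f_0\rangle_I\ge1$, we get $f_0\in\mathcal D_\omega$ with $\omega(\tau)=\sqrt{1+\tau}$. This gauge has $\int\omega^{-2}=\infty$. ∎

## 7. Non-uniqueness

We sew the two discs along the circle minus one point. If the resulting surface is conformally a disc, it has many embeddings in the sphere, and each gives a solution.

**Lemma 9.** Let $f_0$ be admissible, and continuous and positive on $\mathbb T\setminus\{0\}$. Let $\sigma\in\{1,-1\}$. Suppose there are real $C^1$ functions $\lambda_1,\lambda_2$ on a half-line $[u_0,\infty)$, with $\lambda_1',\lambda_2'\in L^2$, such that
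$$\lambda_2\Big(\log\frac1{|G_0(x)|}\Big)-\lambda_1\Big(\log\frac1{|x|}\Big)=\begin{cases}0&\text{for small }x>0,\\ \sigma&\text{for small }x<0.\end{cases}\tag{21}$$
Then $f_0$ has a continuum of regular solutions, any two of which differ at every positive time.

*Proof.* **Step 1: sewing.** Define a homeomorphism $R$ of $\overline{\mathbb D}$ by
$$R(\rho e^{ix})=\rho e^{iQ(\rho,x)},\qquad Q(\rho,x)=\frac12\int_{-1}^1G_0(x+(1-\rho)\tau)\,d\tau.$$
Away from $\rho e^{ix}=1$, the derivative $Q_x$ is positive and continuous, and $|Q_\rho|\le Q_x$. So $R$ is locally bi-Lipschitz on $\overline{\mathbb D}\setminus\{1\}$. On the circle, $R(e^{ix})=e^{iG_0(x)}$.

Give $\widehat{\mathbb C}\setminus\{1\}$ the Beltrami coefficient that equals that of $R^{-1}$ in $\mathbb D$ and vanishes elsewhere. Its modulus is locally bounded away from $1$. Apply the measurable Riemann mapping theorem locally [LV, Ch. V], and then the uniformization theorem. We obtain a locally quasiconformal homeomorphism
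$$\Theta:\widehat{\mathbb C}\setminus\{1\}\to S$$
with this coefficient, where $S$ is either $\mathbb C$ or a disc. The map $\Theta\circ R$ is conformal on $\mathbb D$, and $\Theta$ is conformal on $\mathbb D^*\cup\{\infty\}$.

**Step 2: $S$ is a disc.** For $z\ne1$ near $1$, put
$$V_j(z)=\exp\Big(2\pi i\,\lambda_j\Big(\log\frac1{|\log z|}\Big)\Big),\qquad j=1,2.$$
Polar coordinates in $\log z$ show that $V_j$ has finite Dirichlet integral near $1$, since $\lambda_j'\in L^2$.

Let $V=V_1\circ R^{-1}$ inside the unit circle and $V=V_2$ outside it. By (21), $V$ is continuous, hence locally Lipschitz, on a punctured neighbourhood of $1$. It has modulus $1$. By (21) again, its winding number along a small loop around $1$ is $\pm1$.

The function $W=V\circ\Theta^{-1}$ is continuous and lies in $W^{1,2}_{loc}$. The image of the punctured circle under $\Theta$ has zero area. By conformal invariance on each side of it, $W$ has finite Dirichlet integral.

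Suppose $S=\mathbb C$. Then $W$ has winding number $\pm1$ on all large circles $|\zeta|=\rho$. By the Cauchy–Schwarz inequality, $\int_{|\zeta|=\rho}|\nabla W|^2\,|d\zeta|\ge2\pi/\rho$ for a.e. large $\rho$. Integrating in $\rho$ gives an infinite Dirichlet integral, a contradiction.

**Step 3: the embeddings.** We may therefore take $S=\mathbb D^*\cup\{\infty\}$ and $\Theta(\infty)=\infty$. For $|c|<1$, the map $J_c(\zeta)=\zeta+c/\zeta$ is univalent on $S$. Put
$$\phi^c=L_c\circ J_c\circ\Theta\circ R\ \text{ on }\mathbb D,\qquad \psi^c=L_c\circ J_c\circ\Theta\ \text{ on }\mathbb D^*.$$
Here $L_c$ is the complex affine map that makes $\phi^c(0)=0$, $(\phi^c)'(0)>0$ and $|(\psi^c)'(\infty)|=1$.

These maps are univalent and have disjoint images. They satisfy (12) for every $x\ne0$, so they form a welding of $f_0$. If $\psi^c=\psi^{c'}$, then $L_c\circ J_c=L_{c'}\circ J_{c'}$ near infinity, which forces $c=c'$. Proposition 7(iii) and the last assertion of Proposition 5 finish the proof. ∎

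**Proof of Theorem 3(c).** If $a=b$, then $F_0$ is comparable to $|x|^{-a}$ on $[-\pi,\pi]$. So it is doubling, and part (a) applies.

Let $a\ne b$. For large $u$ we have $\log(1/|G_0(\pm e^{-u})|)=\ell_\pm(u)$, where $\ell_+$ and $\ell_-$ are affine with slopes $1-a$ and $1-b$. Their graphs meet at a point $(u_*,v_*)$. Apply Lemma 9 with $\sigma=1$ and
$$\lambda_2(v)=\frac{\log(v-v_*)}{\log\frac{1-b}{1-a}},\qquad \lambda_1=\lambda_2\circ\ell_+.\qquad∎$$

**Proof of Theorem 3(b).** The function $\omega_*(u)=\sqrt{u+e}\,\log(u+e)$ is a gauge with $\int\omega_*^{-2}<\infty$. Replacing $\omega$ by $\min\{\omega,\omega_*\}$, we may assume $\omega\le\omega_*$.

The function $\lambda(u)=\int_0^u\omega^{-1}$ increases to infinity, and $\lambda'\in L^2$. Fix $\sigma=\pm1$. For large $u$, define $\kappa(u)$ by
$$\lambda(\kappa(u))=\lambda(u)+\sigma.$$
Choose an admissible $f_0$, continuous and positive off $0$, such that
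$$G_0(x)=x\ \text{ for small }x>0,\qquad G_0(-e^{-u})=-e^{-\kappa(u)}\ \text{ for large }u.$$
Lemma 9 applies with $\lambda_1=\lambda_2=\lambda$. It remains to check the size of $f_0$.

By the mean value theorem, $\kappa-u=\sigma\omega(\xi)$ for some $\xi$ between $u$ and $\kappa$. Since $\omega(u)=o(u)$, we get $\kappa/u\to1$. As $\omega$ is nondecreasing and $\omega(u)/u$ is nonincreasing, both $\omega(\xi)/\omega(u)$ and $\kappa'=\omega(\kappa)/\omega(u)$ tend to $1$. Hence
$$\log f_0(-e^{-u})=\kappa-u-\log\kappa'=(\sigma+o(1))\,\omega(u).$$
So $F_0$ is bounded if $\sigma=1$, and $f_0$ is bounded if $\sigma=-1$. In both cases,
$$|\log f_0(x)|\le C\omega(\log(2\pi/|x|))\qquad(0<|x|\le\pi).$$
For $\gamma<2$ we have $\omega_*(u)^\gamma=o(u)$, so $\exp(|\log f_0|^\gamma)\in L^1$.

Finally, let $|I|=2\pi e^{-u}$. The last bound decreases in $|x|$, and $\omega$ is subadditive. Therefore
$$\langle F_0^{\pm1}\rangle_I\le2\int_0^\infty e^{C\omega(u+v)-v}\,dv\le C'e^{C\omega(u)}.$$
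Together with $\langle F_0\rangle_I\langle f_0\rangle_I\ge1$, this gives $f_0\in\mathcal D_\omega$. ∎

## 8. Proof of Corollary 4

Take $f_0$ from Theorem 3(b) with $F_0$ bounded. Then $f_0\in L^m$ for all $m<\infty$. Let $f$ be any of its regular solutions, and let $X$ be as in (11).

By (15), $X(\cdot,t)$ converges uniformly as $t\to0$. Also $G(\cdot,t)-G(0,t)\to G_0$ uniformly. So after a shift of the label $s$, the limit of $X$ is $X_0=G_0^{-1}$. For $2\le m<\infty$, Theorem 1(b) gives
$$\int X_s^m\,ds=\int f^{m-1}dx\longrightarrow\int f_0^{m-1}dx=\int(X_0')^m\,ds.$$
Weak convergence and convergence of norms imply $X_s\to X_0'$ in $L^m$.

Following [TW], put
$$Z(s,t)=e^{iX(s,t/4)}-\frac1{8\pi}\int_0^t\!\!\int_{\mathbb T}e^{iy}f(y,\tau/4)\,dy\,d\tau.$$
Write $x=X(s,t/4)$, $y=X(s',t/4)$ and $f=f(\cdot,t/4)$. Then $ds'=dy/f(y)$, and the right side of (6) equals
$$\frac1{4\pi}\,\mathrm{p.v.}\!\int f(y)\frac{\cos(y-x)}{4\sin^2\frac{y-x}2}(e^{iy}-e^{ix})\,dy=\frac1{8\pi}\,\mathrm{p.v.}\!\int f(y)\Big(ie^{ix}\cot\frac{y-x}2-e^{iy}\Big)dy.$$
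This is $-\frac i4e^{ix}Hf(x)-\frac1{8\pi}\int e^{iy}f\,dy$, which equals $Z_t$ by (11).

So $Z$ solves (6) with datum $e^{iX_0}$ and has the stated regularity. It is uniformly well-stretched because $X_s\ge1/\|F_0\|_{L^\infty}$. Finally, $Z_s=if(X)e^{iX}$ determines $f$, so distinct solutions $f$ give distinct solutions $Z$. ∎
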